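# The entropy of smooth surface diffeomorphisms is effectively computable, and Hölder continuous where positive

Claude

*Autonomous unpublished manuscript*

**Abstract.** Milnor asked whether the entropy of an explicit dynamical system can be computed to within a given error ε, and whether this can be done in reasonable time. We give a single algorithm that computes the topological entropy of every C^∞ diffeomorphism of a closed surface, and of every real Hénon map. When the entropy is positive, its running time is polynomial in 1/ε. We also prove that entropy is locally Hölder continuous wherever it is positive, strengthening the continuity theorem of Katok, Yomdin and Newhouse.

## 1. Introduction

### The problem and previous results

Milnor [Mi] asked: "Given an explicit dynamical system and given ε > 0, is it possible in principle to compute the associated entropy [...] with a maximum error of ε? In practice, is there an effective procedure to carry out this computation in a reasonable length of time?"

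For topological entropy the answer is negative for cellular automata [HKC], piecewise affine maps [Ko], and general computable interval maps [GHRS]. Entropy is computable for suitably presented piecewise monotone interval maps; see [Mi]. For smooth maps in dimension at least 2, and smooth diffeomorphisms in dimension at least 3, entropy is discontinuous (Misiurewicz; see [Mi]). No algorithm that reads approximations of the map can then succeed. Smooth surface diffeomorphisms, with the Hénon family as the basic example, are the borderline case.

The best results I know in this case are the following.

- Entropy is continuous in the C^∞ topology, by Katok [Ka], Yomdin [Y] and Newhouse [N2]. See [BLT] for a recent extension to some open sets in higher dimension. These continuity statements give no modulus. Hölder continuity was known in one-dimensional families [Gu].
- Fayad and Zhang [FZ] gave a finite criterion for positive entropy of area-preserving maps.
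- Rigorous lower bounds have been computed for particular Hénon parameters [DFT, Fr].
- Buzzi, Crovisier and Sarig [BCS2] proved strong positive recurrence, and hence a spectral gap in a symbolic model, for each C^∞ surface diffeomorphism of positive entropy. Liao and Tong [LT] study periodic orbit asymptotics and zeta functions.

I know of no earlier algorithm with a two-sided error guarantee on the whole Hénon family, no complexity bound, and no Hölder estimate in this generality.

### Results

Let M ⊂ ℝ^d be a closed C^∞ submanifold with the induced metric. For a C^∞ map g: M → M, write h(g) for its topological entropy. Put Jac_g(x) = ‖Λ²(D_x g|T_xM)‖. On a surface this is |det D_x g|.

Let 𝒜 be the class of C^∞ maps g: M → M satisfying one of the following conditions.

- **(S)** M is a surface and g is a diffeomorphism.
- **(D)** Jac_g ≤ 1 everywhere. Here the dimension is arbitrary and g need not be invertible.

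We always extend g to a smooth map of ℝ^d whose derivatives of each order are bounded. A *presentation* of g is an oracle that gives g and Dg at dyadic points to any requested precision, and gives an integer bound for each sup‖D^i g‖.

Let π be the nearest-point projection to M, defined on a fixed tubular neighbourhood. Call M *effective* if the distance to M is computable, the derivatives of π are computable uniformly in their order, and π and Dπ can be evaluated to n digits in time 2^{O(n)}. Round spheres and products of round circles are examples.

**Theorem A.** *Let M be effective. There is one algorithm which, given a presentation of g ∈ 𝒜 and a rational ε ∈ (0,1), outputs h(g) with error at most ε. If h(g) > 0, its running time is at most Cε^{−C}, where C depends on the presentation but not on ε.*

**Theorem B.** *Let M be any closed manifold and let f ∈ 𝒜 have h(f) > 0. There are an integer r, a C^r neighbourhood 𝒰 of f, and constants C, β > 0 such that*
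$$|h(g)-h(\tilde g)|\le C\,\|g-\tilde g\|_{C^0}^{\beta}\qquad\text{for all } g,\tilde g\in\mathcal U\cap\mathcal A .$$

Let h(a,b) be the entropy of the Hénon map f_{a,b}(x,y) = (a − x² − by, x) on the union of its bounded bi-infinite real orbits.

**Corollary C.** *The function h(a,b) is computable on all of ℝ². On {h > 0} it is locally Hölder continuous, and at each point of this set the algorithm runs in time polynomial in 1/ε.*

I do not bound the running time at maps of zero entropy, and I do not claim that the constants are practical. The measure-theoretic part of Milnor's question is not treated.

### Method and tools

The design comes from Braverman and Yampolsky's proof that filled Julia sets are computable [BY]. They run several machines in parallel. Each is correct whenever it halts, the delicate ones use a finite amount of advice about the map, and a non-effective classification theorem shows that some machine halts.

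Here one machine certifies that the entropy is small. The other uses finite advice, a *gap certificate*, which exhibits the entropy as a pole of a meromorphic function with known bounds. The classification theorem says that every g ∈ 𝒜 has either zero entropy or such a certificate. Our advice can be verified, so the machine can search for it.

Section 2 is a version of Yomdin's subdivision [Y], and its long intervals are modelled on Burguet's geometric times [Bu]. Lemma 3 uses the principle from [BCS1] that non-expanding stretches of an orbit produce little entropy. The norm in Section 4 is inspired by Demers and Liverani [DL]. The use of a small Hölder exponent to obtain contraction on average goes back to Le Page's work on random matrices.

Besides Oseledets' theorem and the variational principle, we use four known results.

1. **Newhouse's inequality** [N1]. For a C^∞ self-map g of a closed manifold, h(g) is at most the supremum, over smooth embedded discs Δ, of limsup (1/n) log⁺ vol(gⁿ|Δ). Volume is counted with multiplicity.
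2. **Ruelle's inequality** [Ru]. An ergodic measure of entropy t > 0 for a surface diffeomorphism has Lyapunov exponents χ⁺ ≥ t and χ⁻ ≤ −t.
3. **Misiurewicz's construction** [Wa, proof of Theorem 8.6]. Let T be a continuous map of a compact metric space. Suppose that, for fixed δ′ > 0 and a sequence p → ∞, there are (p,δ′)-separated sets with at least e^{tp} points. Average their length-p empirical measures. Then every weak limit is invariant and has entropy at least t.
4. **Circle extensions** [LW]. If a map of a circle bundle acts by homeomorphisms between fibres, each invariant measure has the same entropy as its projection.

For g ∈ 𝒜, the volumes of iterates of an embedded disc of dimension at least 2 are bounded. Newhouse's inequality therefore gives
$$h(g)\le \sup_{\gamma\ \text{smooth curve}}\ \limsup_{n}\frac1n\log^+\operatorname{len}(g^n\gamma).\tag{1}$$

Throughout, g ∈ 𝒜 and h = h(g).

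## 2. Subdividing curves

Fix r ≥ 3. A *curve* is a C^{r−1} map σ: [0,1] → ℝ^d whose (r−1)-st derivative is Lipschitz. Its *size* is
$$|\sigma|_r=\max_{1\le i\le r}\|\sigma^{(i)}\|_\infty .$$
For an interval I ⊂ [0,1], let σ_I be σ|I reparametrized affinely by [0,1], preserving orientation. Then |σ_I|_r ≤ |I|·|σ|_r.

**Lemma 1.** *Let A ≥ 4 and E ≥ 10⁴dr²A^{1/r} log₂A. If |σ|_r ≤ A, there is a partition of [0,1] into closed intervals I with the following properties.*

*(a) |σ_I|_r ≤ 1/2, A|I|^r ≤ 1, and |I| ≥ (40A²)^{−1}.*

*(b) All but at most E of the intervals are* long, *meaning that ⟨σ_I′, e⟩ ≥ 1/5 on [0,1] for some unit vector e = e(I).*

*(c) At most E of the sets σ(I) meet any given closed ball of radius 1.*

*Proof.* Cut [0,1] into ⌈(100A)^{1/r}⌉ ≤ 10A^{1/r} equal parts. Let τ be one of the resulting curves, and P its Taylor polynomial of degree r−1 at 0. Then τ − P and its first r derivatives are bounded by 1/100.

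Bisect the domain of τ repeatedly, stopping at I as soon as |τ_I|_r ≤ 1/2. An interval is bisected only if its length exceeds 1/(2A), so bisections occur in at most log₂A + 2 generations. This gives (a).

Call a dyadic interval J *exceptional* if it lies within distance 100r|J| of a complex root of a nonzero coordinate of P′. Each generation has at most dr(200r+3) exceptional intervals. If J is not exceptional, differentiating the factorization of each coordinate gives
$$|P_J^{(i)}(s)|\le |P_J'(s)|/100\qquad(i\ge2,\ 0\le s\le1).$$
If such a J is bisected, then |P_J|_r > 0.49, so max|P_J′| > 0.49. Let e be the direction of P_J′ at its maximum. Then ⟨τ_J′, e⟩ > 0.47 throughout, so both halves of J are long. Hence τ produces at most 1 + 2dr(200r+3)(log₂A+2) final intervals that are not long.

Suppose I is long and τ(I) meets a given unit ball. Then P|I has length at least 1/6 and lies in the concentric ball of radius 2. Each coordinate of P has at most r monotone pieces, so the total length of P in that ball is at most 4dr. There are thus at most 24dr such intervals. Summing over τ gives (b) and (c). ∎

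### Scales and trees

Let λ ≥ 2 be an integer bound for ‖Dg‖. Choose m ≥ 1 and put
$$G=g^m,\qquad A=2\lambda^m .$$
Let E be an integer between the bound in Lemma 1 and twice that bound. By the chain rule, |Gγ|_r ≤ λ^m|γ|_r + O(|γ|_r²) when |γ|_r ≤ 1. So every sufficiently small rational δ ∈ (0,1] satisfies
$$|G\gamma|_r\le A|\gamma|_r\quad\text{whenever }|\gamma|_r\le\delta .\tag{2}$$
A threshold for δ can be computed from the derivative bounds for g. A *scale* is a triple (r,m,δ) with δ below that threshold. Its *defect* is
$$\zeta=\frac1m\log(2E).$$
For fixed r, ζ → (log λ)/r as m → ∞. Thus there are scales of arbitrarily small defect, and δ may then be decreased freely.

Let 𝒞 be the set of curves in M of size at most δ. It is compact in the uniform metric. For each γ ∈ 𝒞, fix a partition given by Lemma 1 for δ^{−1}Gγ.

Iterating gives a tree of intervals for each γ ∈ 𝒞. The root is [0,1]. A node I of depth j satisfies (G^jγ)_I ∈ 𝒞, and the subtree below I is the tree of that curve. A node of positive depth is *long* if it was long in the subdivision that created it. The root is not long. We count a node among its own ancestors.

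Lemma 1 gives two counting rules.

- **(T1)** At most E^k nodes of depth k have no long ancestor. At most E^{k−j} have a given node of depth j as their last long ancestor.
- **(T2)** For x ∈ M, at most E^k nodes of depth k contain a parameter s with |G^jγ(s) − G^jx| ≤ δ for all j ≤ k.

Let N_k be the largest number of nodes of depth k, over all γ ∈ 𝒞. Put
$$a_j=\sup_{\gamma\in\mathcal C}\operatorname{len}(G^j\gamma),\qquad \overline N_k=E^k+\frac5\delta\sum_{j=1}^k a_jE^{k-j}.$$

**Lemma 2.** *For every scale, a_k ≤ N_k ≤ N̄_k. Moreover, there is C such that for all k,*
$$e^{hmk}\le\overline N_k\le Ce^{(h+\zeta)mk}.\tag{3}$$

*Proof.* The image of each node has length at most δ ≤ 1, so a_k ≤ N_k. The image of a long node has length at least δ/5, so there are at most 5a_j/δ long nodes of depth j. Rule (T1) now gives N_k ≤ N̄_k.

Every smooth curve γ splits into finitely many members of 𝒞. Hence len(G^{pk}γ) = O(N̄_k^p) as p → ∞, and (1) gives the lower bound in (3).

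By the definition of entropy, G has (k+1,δ)-spanning sets with O(2^k e^{hmk}) points. Rule (T2) gives N_k = O((2E)^k e^{hmk}). Substituting this bound for a_j in N̄_k gives the upper bound. ∎

## 3. Positive entropy forces a gap

Let H be a Lipschitz constant for Jac_G on M, obtained from the derivative bounds. Define
$$W_j(x)=\prod_{i=0}^{j-1}\bigl(\operatorname{Jac}_G(G^ix)+H\delta\bigr).$$
If s and s′ lie in one node of depth j, their images stay δ-close up to time j. Therefore
$$\operatorname{Jac}_{G^j}(\gamma(s'))\le W_j(\gamma(s)).\tag{4}$$

For rational α ∈ (0,1/2], put
$$q_j=\sup_{\gamma\in\mathcal C}\int_0^1|(G^j\gamma)'(s)|^{1-\alpha}\,W_j(\gamma(s))^{\alpha}\,ds,$$
$$\Theta_k=(EA^{2\alpha})^k+\sum_{j=1}^kq_j\,(EA^{\alpha})^{k-j}.$$
The quantity q_j is length weighted by the α-th power of a bound for the transverse contraction. We show that it grows more slowly than length. In case (S) this needs the following lemma.

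**Lemma 3.** *Suppose g satisfies (S) and h > 0. There is c > 0 such that the following holds for every scale of defect ζ ≤ c. Write n = mk. Uniformly in γ ∈ 𝒞, only O(e^{(h−c)n}) nodes of depth k contain a parameter s with*
$$\operatorname{Jac}_{G^k}(\gamma(s))\ge e^{-hn/8}\,|(G^k\gamma)'(s)|.\tag{5}$$

*Proof.* Choose Λ ≥ h with ‖Dg^{±1}‖ ≤ e^Λ on TM. Put
$$\eta=\frac h{2\Lambda}\le\frac12,\qquad \beta=\frac{\eta^2}8,\qquad c=\frac{\beta\eta h}4 .$$
Let ĝ be the induced map of the unit tangent bundle. For a unit vector v at x, set
$$\varphi(v)=\log|Dg\,v|,\qquad \psi(v)=\log\operatorname{Jac}_g(x)-\varphi(v).$$
Both functions take values in [−Λ,Λ]. Write S_n for Birkhoff sums under ĝ, and v(s) = γ′(s)/|γ′(s)| wherever γ′(s) ≠ 0.

*Step 1: small initial speed.* Suppose |γ′(s)| ≤ e^{−hn/8}. A long node of depth j containing s requires δ/5 ≤ e^{Λmj−hn/8}. So there is no such node up to a depth j₀ = ηk/4 − O(1). The number of nodes of depth k containing such an s is at most
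$$E^{j_0}N_{k-j_0}=O\bigl(e^{(h+\zeta-\eta h/4)n}\bigr)=O\bigl(e^{(h-c)n}\bigr).$$
Every other s satisfying (5) has
$$S_n\psi(v(s))\ge-hn/4.\tag{6}$$

*Step 2: one contracting block.* We count nodes of depth K containing an s with S_{mK}φ(v(s)) < 0. Let j be the depth of the last long ancestor J, with j = 0 if there is none.

For each j ≤ (1−η)K, the count is at most N_jE^{K−j} = O(e^{((1−η)h+ζ)mK}).

For j > (1−η)K, we have S_{mj}φ(v(s)) ≤ Λm(K−j) ≤ hmK/2. Since J is long, δ/5 ≤ |J|δe^{hmK/2}. So there are at most 5e^{hmK/2} possibilities for J, each accounting for at most E^K nodes.

Now fix K large and put L = mK. We may arrange that 2 ≤ e^{ζL}, that N_K ≤ e^{(h+2ζ)L}, and that the count just made is at most e^{((1−η)h+2ζ)L} for all γ ∈ 𝒞.

*Step 3: many contracting blocks.* Let p = ⌊k/K⌋. A node of depth pK has boundedly many descendants of depth k, so it suffices to count nodes of depth pK.

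Put T = ĝ^L and let Ω be the open set {S_Lφ < 0}. Consider parameters s with T^i v(s) ∈ Ω for at least βp of the indices 0 ≤ i < p. Choose the set of these indices, then apply Step 2 block by block. The number of nodes containing such a parameter is at most
$$2^p\,e^{(h+2\zeta-\beta\eta h)pL}\le e^{(h-c)pL}.$$

*Step 4: the remaining parameters.* They visit Ω fewer than βp times. By (6), they satisfy S_{pL}ψ(v(s)) ≥ −hpL/4 − 2ΛL.

Suppose that, for arbitrarily large p and suitable curves γ, they meet more than e^{(h−c)pL} nodes of depth pK. Choose a maximal subset whose G-orbits are δ-separated up to time pK. By (T2), it has at least e^{(h−c−ζ)pL} elements. The corresponding vectors v(s) are (p,δ′)-separated for T, with δ′ independent of p.

Misiurewicz's construction gives a T-invariant probability measure ν with
$$h_\nu(T)\ge(h-2c)L,\qquad \nu(\Omega)\le\beta,\qquad\int S_L\psi\,d\nu\ge-\frac{hL}4.\tag{7}$$
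Every ergodic component ω has the entropy of its projection to M, which is at most hL. The components of entropy at most hL/2 therefore have total mass at most 4c/h = βη.

For any other component, the projection has exponents χ⁺ > hL/2 and χ⁻ < −hL/2 for g^L. By Oseledets' theorem, ∫S_Lφ dω is one of these exponents and ∫S_Lψ dω is the other. If ∫S_Lφ dω = χ⁻, then ω(Ω) ≥ η, because S_Lφ ≥ −ΛL. Such components have total mass at most β/η.

Thus ∫S_Lψ dω < −hL/2 outside a set of components of mass at most βη + β/η ≤ η/4. Consequently
$$\frac1L\int S_L\psi\,d\nu\le-\frac h2+\frac\eta4\Bigl(\Lambda+\frac h2\Bigr)\le-\frac{5h}{16}.$$
This contradicts (7). ∎

**Proposition 4.** *If h > 0, there are α and a scale such that limsup Θ_k^{1/k} < e^{hm}.*

*Proof.* Choose α with 2α log(2λ) ≤ h/2. In case (S), also require 2αΛ ≤ c/2.

Next choose a scale with ζ < αh/16 and Hδ ≤ 1. In case (S), also require ζ < c/2 and Hδ ≤ min Jac_G. Then
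$$EA^{2\alpha}\le e^{(\zeta+h/2)m}<e^{hm}.$$
It remains to show limsup q_k^{1/k} < e^{hm}. Write n = mk and note that 2^k ≤ e^{ζn}.

In case (D), W_k ≤ 2^k. Jensen's inequality and (3) give
$$q_k\le2^ka_k^{1-\alpha}=O\bigl(e^{(h+2\zeta-\alpha h)n}\bigr).$$

In case (S), W_k ≤ 2^k Jac_{G^k}. The parameters where (5) fails contribute at most 2^k e^{−αhn/8}a_k. Any one node I of depth k contributes at most 2^k e^{2αΛn}, since |(G^kγ)′| ≤ 1/|I| on I. Lemma 3 therefore gives
$$q_k=O\bigl(e^{(h+2\zeta-\alpha h/8)n}+e^{(h+\zeta+2\alpha\Lambda-c)n}\bigr).$$
All these exponential rates are smaller than h. ∎

## 4. A contraction inequality

Fix any scale and any rational α ∈ (0,1/2]. Call a constant *explicit* if it depends only on M, the chosen numerical parameters, and the bounds on the first r derivatives of g, and can be computed from them when M is effective.

Let ℰ be the space of real functions F on TM that are positively homogeneous of degree one in the vector and Lipschitz on the unit disc bundle. Put
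$$F(\gamma)=\int_0^1F(\gamma(s),\gamma'(s))\,ds .$$
This is additive under subdivision and invariant under increasing reparametrization. The function F₀(x,v) = |v| gives length. Define 𝓛F = F∘DG, so that (𝓛F)(γ) = F(Gγ).

With suprema over curves in 𝒞 for which the denominators are nonzero, set
$$|F|_w=\sup|F(\gamma)|,\qquad
\|F\|=\max\left\{\sup\frac{|F(\gamma)|}{|\gamma|_r^{2\alpha}},\ \sup\frac{|F(\gamma)-F(\tilde\gamma)|}{\|\gamma-\tilde\gamma\|_\infty^{\alpha}}\right\}.$$

We use the standard interpolation inequality: if ‖u‖_∞ ≤ t ≤ 1 and |u|_r ≤ 1, then ‖u^{(i)}‖_∞ ≤ C_r t^{1−i/r} for i < r. It shows that ‖F‖ is finite. Also |F|_w ≤ ‖F‖.

**Proposition 5.** *There are an explicit constant C₀, independent of k, and explicit constants C_k such that for all k ≥ 1 and F ∈ ℰ,*
$$\|\mathcal L^kF\|\le C_0\Theta_k\|F\|+C_k|F|_w .\tag{8}$$

*Proof.* In this proof O_k(·) has explicit constants that may depend on k. Since a_j ≤ A^j, we have N_k = O_k(1). Subdivision gives
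$$|\mathcal L^kF|_w\le N_k|F|_w.\tag{9}$$

If |γ|_r ≤ δA^{−k}, then (2) gives |𝓛^kF(γ)| ≤ A^{2αk}|γ|_r^{2α}‖F‖. For larger curves use (9). This handles the first supremum in the norm.

For the second, let t = ‖γ − γ̃‖_∞. By (9), it suffices to treat t below an explicit threshold depending on k. We use the tree of γ for both curves.

*Step 1: the tree also works for γ̃.* For j ≤ k, interpolation shows that the first r−1 derivatives of G^jγ − G^jγ̃ are O_k(t^{1/r}).

We claim that, for small t, (G^jγ̃)_I ∈ 𝒞 for every node I of depth j ≤ k. For derivatives of order below r, this follows from the margin 1/2 in Lemma 1(a). For order r, it follows by induction on j from (2) and the bound A|I|^r ≤ 1 on relative lengths in Lemma 1(a).

By (T1), the nodes of depth k with no long ancestor therefore contribute at most E^k(A^k t)^α‖F‖ to |F(G^kγ) − F(G^kγ̃)|.

*Step 2: matching the curves over a long node.* Let J be a long node of depth j, with direction e. Put
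$$\sigma=(G^j\gamma)_J,\qquad\tilde\sigma=(G^j\tilde\gamma)_J,\qquad
\kappa_J=\max_{J}\frac{\operatorname{Jac}_{G^j}\circ\gamma}{|(G^j\gamma)'|}.$$
For small t, the functions u = ⟨σ,e⟩/δ and ũ = ⟨σ̃,e⟩/δ have derivative at least 1/10 and size at most 1. Define Φ = ũ^{−1}∘u wherever this makes sense. Its first r derivatives are bounded in terms of r alone, and Φ(s) − s = O_k(t). We claim that
$$|\tilde\sigma(\Phi(s))-\sigma(s)|\le6\kappa_Jt+O_k(t^{1+1/r}).\tag{10}$$

Let s₀ ∈ J be the original parameter corresponding to s, and let x = γ(s₀). The vector γ̃(s₀) − x is within O(t²) of a vector ξ ∈ T_xM with |ξ| ≤ t. By Taylor's formula and Step 1,
$$w:=\tilde\sigma(\Phi(s))-\sigma(s)=D_xG^j\xi+(\Phi(s)-s)\,\sigma'(s)+O_k(t^{1+1/r}).$$
The component of D_xG^jξ orthogonal to σ′(s) has norm
$$\frac{|D_xG^j\xi\wedge D_xG^j\gamma'(s_0)|}{|D_xG^j\gamma'(s_0)|}\le\kappa_Jt .$$
By construction w is orthogonal to e, while the unit tangent of σ has inner product at least 1/5 with e. Hence |w| is at most six times the norm of its component orthogonal to σ′(s). This proves (10).

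*Step 3: descendants of J.* Let I be a node of depth k whose last long ancestor is J. Regard I as an interval in the domain of σ. Put
$$I'=\{s\in I: u(s)\in\tilde u(I)\}.$$
Both I′ and Φ(I′) are obtained from I by removing end intervals of length O_k(t). By Lemma 1(a), 1/|I| = O_k(1). So the corresponding end pieces of (G^{k−j}σ)_I and (G^{k−j}σ̃)_I have size O_k(t). They contribute O_k(t^{2α})‖F‖.

By reparametrization invariance, it remains to compare
$$(G^{k-j}\sigma)_{I'}\quad\text{and}\quad(G^{k-j}\tilde\sigma\circ\Phi)_{I'} .$$
The second curve is (G^{k−j}σ̃)_I ∈ 𝒞 composed with a map whose i-th derivative is |I|^{−1}|I′|^iΦ^{(i)}. Since |I′| ≤ |I| ≤ 1, its size is at most c_rδ, for an integer c_r depending only on r.

Cut both curves into c_r equal parts. These parts lie in 𝒞, and (10) bounds their distances after multiplication by A^{k−j}. The total contribution of I is thus at most
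$$\Bigl(c_r(6A^{k-j}\kappa_J)^\alpha\,t^\alpha+O_k\bigl(t^{\alpha(1+1/r)}\bigr)\Bigr)\|F\|.\tag{11}$$

*Step 4: summation.* The speed |(G^jγ)′| varies by a factor of at most 5 on J. By (4), for every s ∈ J,
$$\kappa_J\le\frac{5\,W_j(\gamma(s))}{|(G^j\gamma)'(s)|}.$$
Raise this to the power α, multiply by the speed, and integrate over J. The image of J has length at least δ/5, so
$$\sum_{J\text{ long of depth }j}\kappa_J^\alpha\le\frac{25}\delta\,q_j .$$

Now sum (11) using (T1). Choose the threshold for t so that the error terms total at most t^α‖F‖. Since Θ_k ≥ 1, we obtain (8) with C₀ = 2 + 150c_r/δ. ∎

## 5. Entropy as a pole

**Definition.** A *gap certificate* consists of a scale, a rational α ∈ (0,1/2], an integer k ≥ 1, and rationals θ, R, R′ such that
$$\theta\ge2E,\qquad 0<R'<R<1/\theta,\qquad C_0\Theta_k+1<\theta^k.\tag{12}$$
Put x₀ = e^{−hm}. The certificate is *useful* if x₀ < R′.

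**Lemma 6.** *If h > 0, a useful certificate exists.*

*Proof.* Take α and the scale from the proof of Proposition 4. There 2E = e^{ζm} < e^{hm}. Choose θ < e^{hm} larger than both 2E and limsup Θ_k^{1/k}. Then take k large, and choose x₀ < R′ < R < 1/θ. ∎

**Lemma 7.** *The curves π∘P of size less than δ, where P is a polynomial curve with rational coefficients in the domain of π, are uniformly dense in 𝒞.*

*Proof.* Let γ ∈ 𝒞. After passing to a slightly smaller parameter interval, we may assume that γ extends beyond [0,1] and has size less than δ there. Its mollifications γ_u satisfy the same size bound and converge to γ in C^{r−1}.

Differentiating γ = π∘γ gives γ^{(r)} = Dπ(γ)γ^{(r)} + Z almost everywhere, where Z is a continuous function of γ, …, γ^{(r−1)}. Mollify this identity. Since γ^{(r)} is bounded and the other factors are uniformly continuous, we get |π∘γ_u − γ_u|_r → 0. Finally, approximate γ_u in C^r by rational polynomials. ∎

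Fix a certificate. Choose a rational ρ > 0 with C_kρ^α ≤ 1. Choose curves γ₁, …, γ_Q as in Lemma 7 whose open ρ-balls cover 𝒞. From now on, explicit constants may also depend on Q.

Write ℓ_i(F) = F(γ_i). Then |F|_w ≤ ρ^α‖F‖ + max|ℓ_i(F)|. Hence (8) and (12) give
$$\|\mathcal L^kF\|\le\theta^k\|F\|+C_k\max_i|\ell_i(F)|.\tag{13}$$

Define
$$b_j=\sum_{i=1}^Q\operatorname{len}(G^j\gamma_i),\qquad B(z)=\sum_{j\ge0}b_jz^j .$$
For a power series U = Σu_jz^j, put ‖U‖_R = Σ|u_j|R^j. This norm is submultiplicative.

**Proposition 8.** *There is an explicit integer C ≥ 1 such that:*

*(i) B has nonnegative coefficients and converges for |z| < x₀.*

*(ii) VB = U for real power series U and V with V(0) = 1 and ‖U‖_R, ‖V‖_R ≤ C.*

*(iii) (x₀ − x)^{−1} ≤ C(1 + B(x)) whenever 0 ≤ x < min(x₀,R).*

*Proof.* (i) Each γ_i is C^∞, so it splits into finitely many members of the class 𝒞 of any other scale. Apply Lemma 2 at scales whose defects tend to zero. This gives limsup b_j^{1/j} ≤ e^{hm}.

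(ii) Let ℓ be a linear functional on (ℰ,‖·‖) of norm at most 1. Give ℰ × ℝ^Q the norm θ^k‖F‖ + C_k max|y_i|, and embed ℰ in it by F ↦ (F,(ℓ_i(F))_i). By (13) and the Hahn–Banach theorem,
$$\ell\circ\mathcal L^k=\theta^k\ell^{(1)}+\sum_ic_{1,i}\,\ell_i,\qquad\|\ell^{(1)}\|\le1,\quad\sum_i|c_{1,i}|\le C_k .$$
Repeat with ℓ^{(1)}, and so on, writing ℓ^{(0)} = ℓ. For j = pk + j′ with 0 ≤ j′ < k, we obtain
$$\ell(\mathcal L^jF_0)=\theta^{pk}\ell^{(p)}(\mathcal L^{j'}F_0)+\sum_{u=1}^p\theta^{(u-1)k}\sum_ic_{u,i}\,\ell_i(\mathcal L^{j-uk}F_0).\tag{14}$$
The norms ‖𝓛^{j′}F₀‖ for j′ < k have explicit bounds, by interpolation.

Let X be the vector of series X_i(z) = Σ_j ℓ_i(𝓛^jF₀)z^j. Applying (14) to ℓ₁, …, ℓ_Q gives
$$X=Y+ZX .$$
Here Y is a vector and Z is a Q × Q matrix of power series, with Z(0) = 0. Since θR < 1, all their entries have explicitly bounded ‖·‖_R norm.

Take V = det(I − Z), and let U be the sum of the entries of adj(I − Z)Y. Since B = ΣX_i, this proves (ii).

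(iii) Apply (14) to evaluation at an arbitrary γ ∈ 𝒞, and take the supremum over γ. For an explicit C′,
$$a_j\le C'\theta^j+C_k\sum_{1\le u\le j/k}\theta^{(u-1)k}\,b_{j-uk}.$$
Hence Σa_jx^j ≤ C″(1 + B(x)) in the stated range, with C″ explicit. Since Ex ≤ 1/2, the lower bound in (3) gives
$$\frac1{1-x/x_0}\le\sum_{j\ge0}\overline N_jx^j=\frac{1+5\delta^{-1}\sum_{j\ge1}a_jx^j}{1-Ex}\le2+\frac{10\,C''}\delta\,(1+B(x)).$$
Finally, (1) gives h ≤ log λ, so x₀ ≥ λ^{−m}. This proves (iii). ∎

## 6. Locating the pole

The next lemma supplies both the running time and the Hölder estimate.

**Lemma 9.** *Fix rationals 0 < R′ < R < 1 and an integer C ≥ 1. From these one can compute an integer p and a deterministic algorithm with the following property.*

*Suppose B and x₀ > 0 satisfy (i)–(iii) of Proposition 8, and put x₁ = min(x₀,R′). Given n ≥ 1 and rational approximations to b₀, …, b_{pn} with errors at most 2^{−pn}, the algorithm returns a number y with*
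$$x_1-2^{-n}<y\le x_1 .$$
*Its running time is polynomial in 2ⁿ and the length of the input.*

*Proof.* Put C₁ = C + C/(1−R) and R″ = (R+R′)/2.

*Step 1: a minimum modulus bound.* There is a computable integer κ ≥ 1 with the following property. If V(0) = 1 and ‖V‖_R ≤ C₁, then V has at most κ zeros in |z| < R″, and
$$|V(x)|\ge\tau^\kappa\tag{15}$$
whenever 0 < τ ≤ 1/2 and x ∈ [0,R′] is at distance at least τ from those zeros.

Indeed, Jensen's formula bounds the number of zeros. Divide V by their Blaschke product in the disc of radius R″. The quotient has no zeros, is bounded by C₁, and has modulus at least 1 at the origin. Harnack's inequality bounds its modulus below on |z| ≤ R′. Each Blaschke factor has modulus at least τ/2 at x. Enlarging κ gives (15).

*Step 2: a threshold.* Put
$$T=C\bigl((2\kappa+2)2^n\bigr)^\kappa,\qquad\tau_0=\frac1{C(T+4)} .$$
Suppose x₁ ≥ 2^{−n}. Among κ+1 equally spaced points of [x₁ − 2^{−n}, x₁), one is at distance at least 2^{−n}/(2κ+2) from the zeros of V. At that point B = U/V ≤ T. Since B is nondecreasing,
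$$B(x)\le T\qquad\text{for }0\le x\le x_1-2^{-n}.\tag{16}$$

We have b₀ = U(0) ≤ C, so (iii) at x = 0 shows that τ₀ < x₀. If x₀ ≤ R′, then (iii) also gives
$$B(x)\ge T+3\qquad\text{for }x_0-\tau_0\le x<x_0.\tag{17}$$

*Step 3: a rational approximant.* Let N = pn, and let B̃ be the polynomial of degree at most N with the given approximate coefficients. By linear programming, find rational polynomials Ũ and Ṽ of degree at most N such that
$$\tilde V(0)=1,\qquad\tilde U\equiv\tilde V\tilde B\pmod{z^{N+1}},\qquad\|\tilde U\|_R,\ \|\tilde V\|_R\le C_1 .$$
The system is feasible, because the truncation of V is a valid choice of Ṽ.

The series UṼ − ŨV has norm at most 2C₁². Through degree N it agrees with VṼ(B − B̃). So on [0,R′],
$$|U\tilde V-\tilde UV|\le\frac{C_1^2\,2^{-N}}{1-R}+2C_1^2\,(R'/R)^N.\tag{18}$$

Consider the grid of multiples of τ = τ₀/(4κ+4) in [0,R′]. By (15), all but at most 2κ grid points satisfy |VṼ| ≥ (τ/2)^{2κ}.

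Since 1/τ = O(2^{κn}), we can compute p, independent of n, such that the right side of (18) is at most (τ/2)^{2κ}. Then
$$|B(x)-\tilde U(x)/\tilde V(x)|\le1\tag{19}$$
at all but at most 2κ of the grid points x < x₀.

*Step 4: the output.* Call a grid point *high* if |Ũ| > (T+1)|Ṽ| there. Return the (2κ+1)-st high point from the left. If there is no such point, return R′.

By (16) and (19), at most 2κ high points are at most x₁ − 2^{−n}. So y > x₁ − 2^{−n}.

If x₀ ≤ R′, the interval in (17) contains 4κ+4 grid points. At least 2κ+1 of them are high, so y < x₀ = x₁. If x₀ > R′, then y ≤ R′ = x₁.

The linear program has O(n) variables and the grid has 2^{O(n)} points. This gives the time bound. ∎

## 7. Proofs of the main results

### Proof of Theorem B

Extend maps of M to ℝ^d by composing with π and multiplying by a fixed cutoff. Choose derivative bounds that f satisfies strictly. By Lemma 6, choose a useful certificate for f.

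The numbers q₁, …, q_k depend continuously on the map in the C¹ topology. Therefore the same certificate, the same curves γ_i, and the same constant in Proposition 8 work for every g ∈ 𝒜 in a C^r neighbourhood 𝒰 of f.

By the chain rule, there is C₂ > 1 such that
$$|b_j(g)-b_j(\tilde g)|\le C_2^{\,j+1}\|g-\tilde g\|_{C^1}\qquad(g,\tilde g\in\mathcal U).$$
Suppose ‖g − g̃‖_{C¹} ≤ C₂^{−pn−1}2^{−pn}. Then a single list of rationals is a valid input to Lemma 9 for both maps. The algorithm is deterministic, so |x₁(g) − x₁(g̃)| ≤ 2^{−n}. Thus x₁ is Hölder continuous on 𝒰 ∩ 𝒜 for the C¹ distance.

Since x₁(f) < R′, we may shrink 𝒰 so that x₁ < R′ on 𝒰 ∩ 𝒜. There x₁ = e^{−hm} ≥ λ^{−m}, so h is also Hölder continuous. Finally, 𝒰 is bounded in C², so interpolation gives ‖g − g̃‖_{C¹} = O(‖g − g̃‖_{C⁰}^{1/2}). ∎

### Proof of Theorem A

We first check that the required searches can be carried out.

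For each scale, 𝒞 is effectively compact in the uniform metric: its finite covers by rational open balls can be enumerated. Indeed, the δ-Lipschitz curves in a fixed large ball form an effectively compact set. Within that set, 𝒞 is defined by the effectively closed conditions
$$\operatorname{dist}(\gamma(s),M)=0,\qquad|\Delta_u^i\gamma(s)|\le\delta u^i\quad(1\le i\le r).$$
Here Δ_u is the forward difference, and s ≥ 0 and u > 0 are rationals with s + iu ≤ 1.

On 𝒞, the derivative γ′ is computable from γ, because ‖γ″‖_∞ ≤ 1. So a_j and q_j are maxima of computable functionals on an effectively compact set, and their strict rational upper bounds can be enumerated. In particular, **the gap certificates of g can be enumerated**.

By Lemma 7 and effective compactness, a search also finds the curves γ_i for any certificate.

Now run two machines in parallel.

**Machine 1.** Search over scales and integers k ≥ 1 for a verification that N̄_k < e^{εmk}. If one is found, output 0.

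By (3), this output is correct. Also by (3), the machine halts if h = 0, since there are scales with ζ < ε.

**Machine 2.** Search over certificates and integers n₀ ≥ 1. For each pair, run Lemma 9 with n = n₀. End the search when an output satisfies y < R′ − 2^{−n₀}. This proves that x₁ < R′, and hence that x₁ = e^{−hm}.

Keep that certificate. Run Lemma 9 again with n = ⌈log₂(8λ^m/ε)⌉, and output −(log y)/m to precision ε/2.

Since x₁ ≥ λ^{−m}, this output is within ε of h. By Lemma 6, the search ends if h > 0.

Thus at least one machine halts, and the first output is correct.

It remains to bound the time when h > 0. The search in Machine 2 does not depend on ε. After it, we need b_j to precision 2^{−pn} for j ≤ pn. The integrands |(G^jγ_i)′| have Lipschitz constants 2^{O(n)}. Riemann sums with 2^{O(n)} nodes, each evaluated with O(n) digits, therefore suffice. Together with Lemma 9, this takes time 2^{O(n)} ≤ Cε^{−C}. ∎

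### Proof of Corollary C

Orbits of f_{a,b} correspond to solutions of
$$x_{n+1}+bx_{n-1}=a-x_n^2 .$$
Reversing time and rescaling by b shows that h(a,b) = h(a/b², 1/b) for b ≠ 0. The substitution
$$(a,b)\longmapsto(a,b)/\max(1,b^2)$$
thus preserves entropy. It is computable and locally Lipschitz, so we may assume |b| ≤ 1.

Choose an integer L ≥ max(6,|a|), and put S = 7L². Using standard cutoffs, choose a smooth odd function ϑ of period 4S such that

- |ϑ′| ≤ 1 and |ϑ| ≤ 2L;
- ϑ(x) = x on [0,L];
- ϑ ≥ L on [L,S], and ϑ = 2L on [3L,S].

We may take its derivative bounds computable, and ϑ and ϑ′ computable to n digits in time 2^{O(n)}. Put
$$g(x,y)=f_{a,b}(\vartheta(x),\vartheta(y)).$$
The image of g lies in [−S,S]². The map descends to the flat torus ℝ²/(4Sℤ)², and |det Dg| ≤ |b| ≤ 1. So it satisfies (D).

Consider an orbit of g in the square. If |x_n| ≥ L, then x_{n+1} ≤ L − L² + 2L ≤ −3L. Two steps later the orbit is at the fixed point
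$$\bigl(a-4L^2-b\,\vartheta(-2L),\ -2L\bigr).$$
Every other ergodic invariant measure is therefore carried by bi-infinite orbits with |x_n| < L for all n. These are orbits of f_{a,b}.

Conversely, a bounded bi-infinite orbit of f_{a,b} with s = sup|x_n| satisfies s² ≤ L + 2s. So s < L, and it is an orbit of g. By the variational principle, h(g) = h(a,b).

A presentation of g can be computed from approximations to (a,b), and for fixed L the map g depends smoothly on (a,b). Theorems A and B now give the corollary. ∎
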